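\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

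\title{On discriminants that are perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1995, Darmon and Granville proved that a generalized Fermat equation of fixed hyperbolic signature has finitely many primitive solutions. In signature $(2,3,k)$, this is a statement about cubic polynomials whose discriminant is a $k$-th power. In this paper, we extend it to polynomials of every degree. We show that, when $1/n+1/k<1/2$, the equation $\Delta(f)=cz^k$ has only finitely many non-trivial primitive solutions in monic integral polynomials $f$ of degree~$n$, up to translation. This follows from a finiteness theorem over arbitrary rings of $S$-integers, for which the condition on $(n,k)$ is optimal. The proof attaches to each solution an abelian variety with good reduction outside a fixed set of primes.

As an application, we show that only finitely many nodal hyperelliptic curves $y^2=f(x)$ of degree $2g+1$ over a number field have a given mod~$N$ Galois representation, provided that $g=2$ and $N\geq4$, or $g\geq3$ and $N\geq3$.
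\end{abstract}

\maketitle

\section{Introduction}

\subsection{The discriminant equation}

By a theorem of Gy\H{o}ry~\cite{Gy73}, there are, up to translation, only finitely many monic polynomials in $\Z[x]$ with a given non-zero discriminant. Birch and Merriman~\cite{BM} proved the analogous statement for binary forms of given degree. Both results extend to rings of $S$-integers, where one prescribes only the primes dividing the discriminant; see~\cite{EG17} for an account of this theory.

We are interested in the situation where these primes are unknown, and it is their exponents that are constrained. More precisely, we consider the equation
\begin{equation}\label{E:main}
\Delta(f)=cz^k,\qquad f\in\Z[x]\text{ monic of degree }n,\qquad z\in\Z,
\end{equation}
where $\Delta$ is the discriminant and the integers $n\geq3$, $k\geq2$ and $c\neq0$ are fixed. A solution is \emph{non-trivial} if $z\neq0$. Multiplying the roots of $f$ by $k$-th powers produces infinitely many solutions from a single one, so a coprimality condition is needed. We call a solution \emph{primitive} if, for every prime~$q$, the reduction of $f$ has at least $n-1$ distinct roots in $\overline{\mathbb F}_q$. For $f=x^3+ax+b$ and $q\neq3$, this says that $q$ does not divide both $a$ and~$b$.

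We refer to $(n,k)$ as the \emph{signature}, and we call it \emph{hyperbolic} if
\begin{equation}\label{E:hyperbolic}
\frac1n+\frac1k<\frac12 .
\end{equation}
Thus we require $k\geq7$ for $n=3$, $k\geq5$ for $n=4$, $k\geq4$ for $n=5,6$, and $k\geq3$ for $n\geq7$.

Up to affine substitutions, monic polynomials are parametrized by the weighted projective space $\PP(2,3,\dots,n)$. If the discriminant hypersurface is given multiplicity~$k$, the orbifold canonical class has degree $n(n-1)(1/2-1/n-1/k)$. The philosophy of Lang, Vojta and Campana therefore suggests that primitive solutions are scarce in hyperbolic signature. For $n=3$ the orbifold is a curve, and finiteness follows from the theorem of Darmon and Granville~\cite{DG}. We prove it for every~$n$.

\begin{theorem}\label{T:equation}
If $(n,k)$ is hyperbolic, then equation~\eqref{E:main} has only finitely many non-trivial primitive solutions, up to replacing $f(x)$ by $f(x+b)$ with $b\in\Z$.
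\end{theorem}

For instance, there are only finitely many primitive solutions of degree~$7$ whose discriminant is a non-zero cube, up to translation.

\subsection{Nodal polynomials}

Theorem~\ref{T:equation} is a case of a more general result, in which several pairs of roots may collide at the same prime.

Let $K$ be a number field, $S$ a finite set of finite primes of $K$, and $\calO_S$ the ring of $S$-integers. For a finite prime $\Fq$, we write $v_\Fq$ for the normalized valuation of $K_\Fq$ and for its extension to $\overline K_\Fq$.

\begin{definition}\label{D:nodal}
A monic polynomial $f\in\calO_S[x]$ with $\Delta(f)\neq0$ is \emph{nodal} if, for all $\Fq\notin S$, its reduction modulo~$\Fq$ has no root of multiplicity~$\geq3$. The \emph{thickness} of a double root of the reduction is $2v_\Fq(\alpha-\beta)$, where $\alpha,\beta\in\overline K_\Fq$ are the two roots of $f$ above it. A nodal polynomial is \emph{$k$-nodal} if all its thicknesses, at all $\Fq\notin S$, are multiples of~$k$.
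\end{definition}

The thicknesses at $\Fq$ are positive integers whose sum is $v_\Fq(\Delta(f))$. We say that two monic polynomials of degree $n$ are \emph{equivalent} if they are of the form $f(x)$ and $u^{-n}f(ux+b)$, with $u\in\calO_S^\times$ and $b\in\calO_S$.

\begin{theorem}\label{T:main}
Let $n\geq3$ and $k\geq2$ be integers.
\begin{enumerate}
\item If $(n,k)$ is hyperbolic, then for all $K$ and $S$ the $k$-nodal polynomials of degree $n$ in $\calO_S[x]$ lie in finitely many equivalence classes.
\item If $(n,k)$ is not hyperbolic, then for some $K$ and $S$ they lie in infinitely many classes.
\end{enumerate}
\end{theorem}

Definition~\ref{D:nodal} extends to binary forms (see Section~\ref{S:background}). For these we need an additional hypothesis on the signature.

\begin{theorem}\label{T:forms}
Assume that $n(1/2-1/k)$ is an integer greater than~$1$. Then the $k$-nodal binary forms of degree $n$ over $\calO_S$ lie in finitely many orbits under $\calO_S^\times\times\GL_2(\calO_S)$.
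\end{theorem}

We also obtain information when the exponent varies.

\begin{corollary}\label{C:density}
Fix $n\geq3$, $K$ and $S$. For all $k$ outside a set of natural density zero, every $k$-nodal polynomial $f\in\calO_S[x]$ of degree $n$ satisfies $\Delta(f)\in\calO_S^\times$.
\end{corollary}

\subsection{The classical methods}

The proofs of Gy\H{o}ry and Birch--Merriman start from the fact that the splitting field of $f$ belongs to a finite list. The differences of the roots then satisfy unit equations. Darmon and Granville instead lift the solutions of a Fermat-type equation to a branched covering of~$\PP^1$, and apply Faltings' theorem on curves; see also~\cite{Dar97}.

These two arguments can be combined when $k$ is even. In that case, the splitting field of a $k$-nodal polynomial is unramified outside $S$ and~$2$, and any three roots give a solution of a Fermat-type equation of exponent~$k/2$. This treats the even exponents $k\geq8$. For quartic polynomials and $k\geq7$, one can also pass to the cubic resolvent.

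When $k$ is odd, the splitting field may ramify at the primes dividing~$z$, so the roots do not lie in a known field. When $k=4$ or~$6$, the Fermat curves have genus at most~$1$. To our knowledge, Theorem~\ref{T:equation} was not previously known for any $n\geq5$ with $k$ odd.

\subsection{Our approach}

We work with an abelian variety that depends only on the coefficients of~$f$. As with Darmon's Frey varieties for generalized Fermat equations~\cite{Dar00}, it is chosen so that its local monodromy has order dividing the exponent of the equation. The proof has three steps.

\paragraph*{\bf The Frey variety}
Let $m$ be the denominator of $1/2-1/k$. We attach to $f$ the primitive part $A_f$ of the Jacobian of the curve $y^m=f(x)$.

\paragraph*{\bf Good reduction}
The discriminant of this curve involves the unknown primes dividing $\Delta(f)$. However, when two roots of $f$ are exchanged by a half-twist, the monodromy on $A_f$ has order dividing~$k$. This is a classical property of cyclic coverings of the line~\cite{DM,McM}. We deduce from it that, if $f$ is $k$-nodal, then $A_f$ has good reduction outside $S$ and the primes dividing~$2k$. By the Shafarevich conjecture, proved by Faltings~\cite{Fal}, only finitely many $A_f$ occur.

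\paragraph*{\bf Recovering the polynomial}
Inequality~\eqref{E:hyperbolic} says precisely that the differential $f(x)^{1/k-1/2}\,dx$ is holomorphic. Its periods allow us to recover the cross-ratios of the roots from~$A_f$, up to finitely many choices. This bounds the ideal $\Delta(f)\calO_S$, and the theorems of Gy\H{o}ry and Birch--Merriman then apply.

\medskip

Combining the Shafarevich conjecture with a period map is a well-established way to prove finiteness of integral points on moduli spaces; see for example~\cite{Ull,JL}. For related results on ball quotients, obtained from Albanese varieties, see~\cite{DR}. We make no use of a uniformization by a ball, which is why all hyperbolic signatures can be treated at once. Our results are ineffective.

\subsection{Applications to hyperelliptic curves}

Fix an integer $N\geq7$. By Faltings' theorem applied to twists of the modular curve $X(N)$, only finitely many elliptic curves over $K$ have a given mod~$N$ Galois representation. This is a weak form, at fixed level, of the Frey--Mazur conjecture. In higher dimension, the corresponding question concerns rational points on twisted Siegel modular varieties, where general results rely on Lang's conjecture (see~\cite{AV}). We answer it unconditionally for nodal hyperelliptic curves.

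\begin{theorem}\label{T:torsion}
Assume that $g=2$ and $N\geq4$, or that $g\geq3$ and $N\geq3$. Let $V$ be a finite $\Gal(\overline K/K)$-module. Up to $K$-isomorphism, there are only finitely many curves
\[
H\; :\; y^2=f(x),\qquad f\in\calO_S[x]\text{ nodal of degree }2g+1,
\]
such that $\Jac(H)[N]\simeq V$.

The same conclusion holds for the curves $y^2=F(x,1)$, with $F$ a nodal binary form of degree $2g+2\geq6$, whenever $(2g+2)(1/2-1/N)$ is an integer greater than~$1$.
\end{theorem}

The second part applies for instance to $(g,N)=(2,6)$, $(3,4)$, $(4,5)$ and $(5,3)$. In the excluded case $(g,N)=(2,3)$, the quintic curves with given $3$-torsion have an explicit rational parametrization~\cite{CCR}.

\begin{corollary}\label{C:isogeny}
Let $A/K$ be an abelian variety of dimension $g\geq2$ and let $\ell$ be a prime. There is an integer $e$, depending on $K$, $S$, $A$ and~$\ell$, with the following property. If $f\in\calO_S[x]$ is nodal of degree $2g+1$ and the Jacobian $J$ of $y^2=f(x)$ satisfies $J[\ell^e]\simeq A[\ell^e]$, then $J$ is $K$-isogenous to~$A$.
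\end{corollary}

\begin{remark}
Being nodal restricts the type of bad reduction, but not the set of primes where it occurs. It is a mild condition. A proportion $1-q^{-2}$ of the monic polynomials of degree $n\geq3$ over $\mathbb F_q$ have no triple root. Hence, by Ekedahl's sieve~\cite{Eke}, the monic polynomials of degree $n$ in $\Z[x]$ that are nodal outside $S$ have density $\prod_{q\notin S}(1-q^{-2})\geq6/\pi^2$.
\end{remark}

\subsection{Organisation of the paper}

Section~\ref{S:background} collects the background we need. We construct $A_f$ in Section~\ref{S:Frey}, determine its reduction in Section~\ref{S:reduction}, and study its period map in Section~\ref{S:Torelli}. The finiteness statements for polynomials and forms are proved in Section~\ref{S:finiteness}. Section~\ref{S:sharp} deals with the non-hyperbolic signatures, and Section~\ref{S:torsion} with hyperelliptic curves.

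\section{Background}\label{S:background}

In this section, we describe nodal polynomials locally and state the two finiteness theorems on which our proofs rest.

\subsection{Local structure}

For $\Fq\notin S$, let $K_\Fq^{\nr}$ be the maximal unramified extension of $K_\Fq$ and let $R_\Fq$ be its ring of integers. This is a henselian discrete valuation ring with algebraically closed residue field.

Let $f$ be nodal. By Hensel's lemma, there is a factorization
\begin{equation}\label{E:Hensel}
f=f_1\cdots f_s\cdot(x-b_1)\cdots(x-b_{n-2s})\quad\text{in }R_\Fq[x],
\end{equation}
in which the factors have pairwise coprime reductions and each $f_i$ is a monic quadratic reducing to a square. The thicknesses of $f$ at $\Fq$ are the positive integers $e_i=v_\Fq(\Delta(f_i))$, and
\begin{equation}\label{E:sum}
v_\Fq(\Delta(f))=e_1+\dots+e_s .
\end{equation}

A binary form $F$ of degree $n$ over $\calO_S$ with $\Delta(F)\neq0$ is called \emph{nodal} if, for all $\Fq\notin S$, its reduction is non-zero and has no zero of multiplicity $\geq3$ in~$\PP^1$. After a substitution in $\GL_2(R_\Fq)$ and division by a unit, $F(x,1)$ becomes a monic polynomial of degree~$n$ over~$R_\Fq$, which we call a \emph{local model} of~$F$. The thicknesses of $F$ at $\Fq$ are those of a local model. They are well defined, because a change of model multiplies the differences of the roots by units. We can therefore speak of $k$-nodal forms, and~\eqref{E:sum} still holds. Two forms are \emph{equivalent} if they lie in the same orbit under $\calO_S^\times\times\GL_2(\calO_S)$.

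\subsection{Two finiteness theorems}

\begin{theorem}[Birch--Merriman, Gy\H{o}ry, Evertse--Gy\H{o}ry]\label{T:Gyory}
Let $n\geq3$ and let $\delta\in\calO_S$ be non-zero. The monic polynomials of degree $n$ over $\calO_S$ with discriminant in $\delta\calO_S^\times$ lie in finitely many equivalence classes. The same is true for binary forms of degree~$n$.
\end{theorem}
\begin{proof}
See~\cite{Gy78} for polynomials and~\cite{BM,EG91} for forms. Both are also treated in~\cite{EG17}.
\end{proof}

\begin{theorem}[Faltings]\label{T:Faltings}
Let $L$ be a number field and $T$ a finite set of primes of~$L$. There are only finitely many isomorphism classes of abelian varieties over $L$ of given dimension, equipped with a polarization of given degree, that have good reduction outside~$T$.
\end{theorem}
\begin{proof}
This is~\cite[Satz~6]{Fal}.
\end{proof}

\section{The Frey variety for signature $(n,k)$}\label{S:Frey}

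In this section, we define the abelian variety $A_f$. Until the end of Section~\ref{S:finiteness}, the signature $(n,k)$ is hyperbolic. We write
\[
\mu=\frac12-\frac1k=\frac jm,\qquad j,m>0,\quad\gcd(j,m)=1 .
\]
Then $0<\mu<1/2$, so $m\geq3$. Moreover $m\mid2k$, and~\eqref{E:hyperbolic} is equivalent to $n\mu>1$.

\begin{lemma}\label{L:roots}
Every primitive $m$-th root of unity $\chi\in\C$ satisfies $\chi^2\neq1$ and $(-\chi)^k=1$.
\end{lemma}
\begin{proof}
The first assertion holds as $m\geq3$. For $\chi=e^{2\pi i\mu}$ we have $-\chi=e^{-2\pi i/k}$, and the other primitive $m$-th roots of unity are Galois conjugates of this one.
\end{proof}

Let $\zeta=e^{2\pi i/m}$ and $\Lambda=\Z[\zeta,1/2k]$. Let
\[
\calU=\Spec\Lambda[c_1,\dots,c_n,1/\Delta]
\]
be the scheme of separable monic polynomials $x^n+c_1x^{n-1}+\dots+c_n$. For a point $f$ of $\calU$ with values in a field, we denote by $C_f$ the smooth projective model of
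\[
y^m=f(x).
\]
The covering $x:C_f\to\PP^1$ is tame, and the divisor formed by the roots of $f$ and $\infty$ is \'etale over~$\calU$. Hence the curves $C_f$ are the fibres of a smooth projective curve over~$\calU$. It carries the automorphism $\tau:(x,y)\mapsto(x,\zeta y)$.

Let $\Phi_m$ be the $m$-th cyclotomic polynomial and let $\Psi(X)=(X^m-1)/\Phi_m(X)$.

\begin{definition}
The \emph{Frey variety} of $f$ is the abelian subvariety
\[
A_f=\Psi(\tau)\Jac(C_f)
\]
of $\Jac(C_f)$, equipped with the restriction of the principal polarization.
\end{definition}

The rational Tate modules of $A_f$ are the kernels of $\Phi_m(\tau)$ in those of $\Jac(C_f)$, and the same holds for rational homology over~$\C$. The $A_f$ form a polarized abelian scheme over the connected variety~$\calU_\C$. In characteristic zero, the dimension of $A_f$ and the degree of its polarization therefore depend only on $(n,k)$.

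We write $\Sigma_f\subset\PP^1$ for the branch locus of $C_f\to\PP^1$. It consists of the roots of~$f$, together with $\infty$ when $m\nmid n$. Its cardinality is
\begin{equation}\label{E:nu}
\nu=\lceil n\mu\rceil+\lceil n(1-\mu)\rceil=
\begin{cases}n&\text{if }m\mid n,\\ n+1&\text{if }m\nmid n.\end{cases}
\end{equation}
Since $n(1-\mu)>n\mu>1$, we have $\nu\geq4$.

\begin{remark}\label{R:forms}
The hypothesis of Theorem~\ref{T:forms} says that $(n,k)$ is hyperbolic and $m\mid n$. In this case we define $C_F$, $A_F$ and $\Sigma_F$ for a binary form $F$ in the same way, from the equation $y^m=F(x,1)$. The set $\Sigma_F$ consists of the zeros of $F$ in~$\PP^1$. As $m\mid n$, a linear substitution in $F$ does not change the isomorphism class of $(C_F,\tau)$, and neither does multiplication of $F$ by an $m$-th power.

It follows that, over $\C$, we have $A_F\simeq A_f$ for a monic $f$ such that $\Sigma_f$ is projectively equivalent to~$\Sigma_F$. Similarly, if $\Fq\notin S$ and $\Fq\nmid2k$, then over $K_\Fq^{\nr}$ the Frey variety of a nodal form is isomorphic to that of any of its local models.
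\end{remark}

\section{Good reduction of $A_f$}\label{S:reduction}

The objective of this section is to show that $A_f$ has good reduction at the primes $\Fq\nmid 2k$ where all thicknesses are multiples of~$k$. We first compute over~$\C$, and then pass to mixed characteristic by purity.

\subsection{Local monodromy}

The following lemma is a form of the fact that a half-twist acts on the homology of a cyclic covering by complex reflections; see~\cite{DM,McM}. We include a proof, since the exact order matters for us.

\begin{lemma}\label{L:monodromy}
Let $h\in\C[x]$ be monic and separable of degree $n-2$, with $h(0)\neq0$. Let $f_t=(x^2-t)h(x)$, and let $M$ be the monodromy on $H_1(A_{f_t},\C)$ as $t$ goes once around a small circle centred at~$0$. Then $M^k=1$.
\end{lemma}
\begin{proof}
Choose $\rho>0$ such that $h$ has no zero in the disc $|x|\leq\rho$, and let $0<|t|<\rho^2$. Let $Y_t$ and $Z_t$ be the parts of $C_{f_t}$ lying over $|x|\leq\rho$ and over $\rho\leq|x|\leq\infty$, respectively. Fix a primitive $m$-th root of unity~$\chi$. We use a subscript $\chi$ for the $\chi$-eigenspace of $\tau$ in complex homology.

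The intersection $Y_t\cap Z_t$ is a union of $\gcd(2,m)$ circles, so $\tau^2$ acts trivially on $H_0(Y_t\cap Z_t)$. As $\chi^2\neq1$, the Mayer--Vietoris sequence gives a surjection
\begin{equation}\label{E:MV}
H_1(Y_t)_\chi\oplus H_1(Z_t)_\chi\longrightarrow H_1(C_{f_t})_\chi ,
\end{equation}
which commutes with monodromy.

On $|x|\geq\rho$, the function $1-t/x^2$ has a principal $m$-th root, holomorphic in $x$ and~$t$. Dividing $y$ by this root identifies $Z_t$ with the part of the smooth model of $y^m=x^2h(x)$ lying over $|x|\geq\rho$. The family $Z_t$ is thus trivial, and so is the monodromy on $H_1(Z_t)$.

On $|x|\leq\rho$, the function $h$ has a holomorphic $m$-th root. Dividing $y$ by it, we obtain
\[
Y_t\simeq\{(x,w)\; :\; w^m=x^2-t,\ |x|\leq\rho\}.
\]
The map $(x,w)\mapsto(e^{i\theta/2}x,e^{i\theta/m}w)$ carries $Y_t$ onto $Y_{e^{i\theta}t}$. Taking $\theta=2\pi$, we see that the monodromy on $H_1(Y_t)$ is induced by $\iota\tau$, where $\iota(x,w)=(-x,w)$. Now
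\[
Y_t/\langle\iota\rangle\simeq\{w\in\C\; :\; |w^m+t|\leq\rho^2\}
\]
is the preimage under $w\mapsto w^m$ of a disc containing $0$ in its interior, so it is itself a disc. Hence $\iota$ acts as $-1$ on $H_1(Y_t)$, and the monodromy on $H_1(Y_t)_\chi$ is the scalar~$-\chi$.

By Lemma~\ref{L:roots}, the $k$-th power of the monodromy is trivial on the source of~\eqref{E:MV}, hence also on its target. The result follows, because $H_1(A_{f_t},\C)$ is the sum of the spaces $H_1(C_{f_t})_\chi$.
\end{proof}

\subsection{Reduction at the primes dividing the discriminant}

Let $\Fq\nmid2k$ be a prime of $K$ and write $R=R_\Fq$. A choice of primitive $m$-th root of unity in $R$ makes it a $\Lambda$-algebra.

\begin{proposition}\label{P:good}
Let $f\in R[x]$ be monic of degree $n$ with $\Delta(f)\neq0$. Assume that its reduction has no root of multiplicity $\geq3$ and that all its thicknesses are multiples of~$k$. Then $A_f$ has good reduction over~$R$.
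\end{proposition}
\begin{proof}
Consider the factorization~\eqref{E:Hensel}. Since $2k$ is invertible in $R$, we can complete squares, and every unit of $R$ is a $k$-th power. As $k\mid e_i$, we can therefore write
\[
f_i=(x-a_i)^2-t_i^k,\qquad a_i,t_i\in R,\quad t_i\neq0 .
\]

Now let $A_i,T_i$ (for $1\leq i\leq s$) and $B_l$ (for $1\leq l\leq n-2s$) be coordinates on an affine space over~$\Lambda$. Let $\calB$ be the open subscheme on which the polynomials
\[
(x-A_i)^2-T_i^k,\qquad x-B_l
\]
have pairwise invertible resultants. Let $\calB^\circ\subset\calB$ be the complement of the divisors $T_i=0$. The scheme $\calB$ is regular and connected, and the product of these polynomials defines a morphism $\calB^\circ\to\calU$. Since $2$ is invertible on $\calB^\circ$, the $2$-adic Tate module of the relative Jacobian is a representation of $\pi_1(\calB^\circ)$. We denote by $W$ the kernel of $\Phi_m(\tau)$ in this representation.

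We claim that the action on $W$ factors through $\pi_1(\calB)$. By the Zariski--Nagata purity theorem~\cite[Expos\'e~X, \S3]{SGA1}, it suffices to show that the inertia group at the generic point of each divisor $T_i=0$ acts trivially. This point has characteristic zero. Its inertia group is thus topologically generated by the image of a small loop in $\calB^\circ(\C)$ around a general point of the divisor. Along such a loop we may keep all the other coordinates fixed, and $T_i^k$ goes $k$ times around~$0$. After translating $x$ by $A_i$, we are in the situation of Lemma~\ref{L:monodromy}, and the loop acts as $M^k=1$. This proves the claim.

The factors in~\eqref{E:Hensel} have pairwise coprime reductions, so $(a_i,t_i,b_l)$ defines a morphism $\Spec R\to\calB$. It maps the generic point into $\calB^\circ$, above the point $f$ of~$\calU$. By the claim, the action of $\Gal(\overline K_\Fq/K_\Fq^{\nr})$ on the $2$-adic Tate module of $A_f$ factors through $\pi_1(\Spec R)$, which is trivial. We conclude by the criterion of N\'eron--Ogg--Shafarevich~\cite[Theorem~1]{ST}.
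\end{proof}

\section{Recovering the roots from $A_f$}\label{S:Torelli}

In this section, we work over $\C$. We show that $A_f$ determines $\Sigma_f$ up to projective equivalence and finitely many choices. The argument is infinitesimal; for the corresponding property of hypergeometric period maps, see~\cite[\S3]{DM}.

Let $U\subset\C^n$ be the set of tuples $\alpha=(\alpha_1,\dots,\alpha_n)$ with distinct entries, and put $f_\alpha=\prod_i(x-\alpha_i)$. By the \emph{cross-ratios of $\Sigma_f$} we mean those of all ordered quadruples of distinct points of~$\Sigma_f$. For $f=f_\alpha$, they are given by finitely many nowhere vanishing regular functions on~$U$.

\begin{lemma}\label{L:derivative}
Let $t\mapsto\alpha(t)$ be a holomorphic map from a disc to $U$, and write $f=f_{\alpha(t)}$. Assume that the polarized abelian varieties $A_f$ are all isomorphic. Then the derivatives $\dot\alpha_i=d\alpha_i/dt$ satisfy
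\begin{equation}\label{E:moments}
\sum_{i=1}^n\frac{\dot\alpha_i\,\alpha_i^{\,r}}{f'(\alpha_i)}=0\qquad\text{for }0\leq r\leq\nu-4 .
\end{equation}
\end{lemma}
\begin{proof}
Consider the differentials
\[
\omega=\frac{x^a\,dx}{y^j},\quad 0\leq a\leq\lceil n\mu\rceil-2,\qquad\qquad
\eta=\frac{x^b\,dx}{y^{m-j}},\quad 0\leq b\leq\lceil n(1-\mu)\rceil-2 .
\]
Both ranges are non-empty because $n(1-\mu)>n\mu>1$. By~\eqref{E:nu}, every $r$ with $0\leq r\leq\nu-4$ is of the form $a+b$.

At $P_i=(\alpha_i,0)$, the function $y$ is a local parameter and $dx$ vanishes to order $m-1$. At a point above $\infty$ with ramification index $e$, the order of $\omega$ is the integer $e(n\mu-a-1)-1>-1$, and the same argument applies to~$\eta$. Hence $\omega$ and $\eta$ are holomorphic on~$C_f$. As $\gcd(j,m)=1$, the class of $\omega$ lies in the kernel of $\Phi_m(\tau)$ in $H^1(C_f,\C)$. This kernel is isomorphic to $H^1(A_f,\C)$ as a variation of Hodge structure.

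After trivializing the homology over the disc, the periods of $A_f$ define a holomorphic map to Siegel space. By assumption its image is countable, so it is constant. The subbundle $H^{1,0}(A_f)$ is therefore preserved by the Gauss--Manin connection. In particular, the derivative of the class of $\omega$ is of type $(1,0)$, and its cup product with $\eta$ is zero.

We now compute this cup product. Every homology class is represented by a cycle avoiding the branch points. Differentiating the periods of $\omega$ under the integral sign, we see that the derivative of its class is represented by
\[
\dot\omega=\mu\left(\sum_{i=1}^n\frac{\dot\alpha_i}{x-\alpha_i}\right)\omega ,
\]
which has poles only at the~$P_i$. Near $P_i$, the function $x$ is a power series in $y^m$ with $x-\alpha_i=y^m/f'(\alpha_i)+O(y^{2m})$. Using $m\mu=j$, we get
\[
\dot\omega=\bigl(j\,\dot\alpha_i\,\alpha_i^a+O(y^m)\bigr)\,y^{-j-1}dy,
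\qquad
\eta=\left(\frac{m\,\alpha_i^b}{f'(\alpha_i)}+O(y^m)\right)y^{j-1}dy .
\]
Since $0<j<m$, the form $\dot\omega$ has no residue at $P_i$, and it has a local primitive
\[
G_i=\bigl(-\dot\alpha_i\,\alpha_i^a+O(y^m)\bigr)\,y^{-j}.
\]
By the reciprocity law for differentials of the first and second kind, the cup product of $\dot\omega$ and $\eta$ is $\pm2\pi\sqrt{-1}$ times
\[
\sum_{i=1}^n\Res_{P_i}(G_i\,\eta)=-m\sum_{i=1}^n\frac{\dot\alpha_i\,\alpha_i^{a+b}}{f'(\alpha_i)} .
\]
This proves~\eqref{E:moments}.
\end{proof}

\begin{proposition}\label{P:Torelli}
Let $A$ be a polarized complex abelian variety. As $f$ runs over the separable monic polynomials of degree $n$ in $\C[x]$ with $A_f\simeq A$, the cross-ratios of $\Sigma_f$ take only finitely many values.
\end{proposition}
\begin{proof}
The family $A_{f_\alpha}$ defines a morphism of algebraic varieties from $U$ to a coarse moduli space of polarized abelian varieties. The set of $\alpha$ with $A_{f_\alpha}\simeq A$ is empty or a fibre of this morphism, so it has finitely many irreducible components. Let $Z$ be one of them. It suffices to show that each cross-ratio is constant on~$Z$. Since the smooth locus of $Z$ is connected and dense, it is enough to check that its derivative vanishes along every holomorphic disc $t\mapsto\alpha(t)$ in~$Z$.

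Fix $t$, write $f=f_{\alpha(t)}$, and let $P\in\C[x]$ be the polynomial of degree at most $n-1$ with $P(\alpha_i)=\dot\alpha_i$ for all~$i$. We may assume $P\neq0$; let $d$ be its degree. By the residue theorem, the sum in~\eqref{E:moments} is the coefficient of $1/x$ in the expansion of $x^rP(x)/f(x)$ at infinity. For $r=n-1-d$, this is the leading coefficient of~$P$, which is non-zero. Lemma~\ref{L:derivative} then forces $n-1-d>\nu-4$, that is,
\[
d\leq2\ \text{ if }\infty\notin\Sigma_f,\qquad d\leq1\ \text{ if }\infty\in\Sigma_f .
\]
Thus $P(x)\,\partial/\partial x$ is a holomorphic vector field on $\PP^1$, and it vanishes at $\infty$ when $\infty\in\Sigma_f$. Its flow consists of M\"obius transformations and agrees to first order with the motion of the points of~$\Sigma_f$. Hence all the cross-ratios have derivative zero.
\end{proof}

\section{Finiteness in hyperbolic signature}\label{S:finiteness}

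We now combine the previous two sections. For the applications, it is convenient to waive the divisibility condition at finitely many primes.

\begin{theorem}\label{T:general}
Let $(n,k)$ be hyperbolic and let $T\supset S$ be a finite set of primes of~$K$. The nodal polynomials of degree $n$ in $\calO_S[x]$ whose thicknesses at all $\Fq\notin T$ are multiples of $k$ lie in finitely many equivalence classes over~$\calO_S$. If $m\mid n$, the same is true for nodal binary forms.
\end{theorem}
\begin{proof}
Let $\calF$ be the set of polynomials, or of forms, under consideration. We view $\overline K$ as a subfield of $\C$ and set $L=K(\zeta)$. Enlarging $T$, we assume that it contains the primes dividing~$2k$. Then $L/K$ is unramified outside~$T$.

For $f\in\calF$, the polarized abelian variety $A_f$ is defined over~$L$. By Proposition~\ref{P:good}, together with Remark~\ref{R:forms} in the case of forms, it has good reduction at the primes of $L$ not above~$T$. By Theorem~\ref{T:Faltings}, the $A_f$ fall into finitely many isomorphism classes. Proposition~\ref{P:Torelli}, again with Remark~\ref{R:forms}, then gives a finite set $\mathcal X\subset\overline K^\times$ containing the cross-ratios of $\Sigma_f$ for all $f\in\calF$.

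Let $\Fq\notin S$, choose an embedding $\overline K\subset\overline K_\Fq$, and put
\[
\kappa_\Fq=\max_{\xi\in\mathcal X}|v_\Fq(\xi)| .
\]
We have $\kappa_\Fq=0$ for all but finitely many~$\Fq$. We claim that every thickness $e$ at $\Fq$ of every $f\in\calF$ satisfies $e\leq2\kappa_\Fq$. For a form, we may pass to a local model, as this does not affect the cross-ratios.

Let $\alpha,\beta$ be the roots above the double root in question, so that $e=2v_\Fq(\alpha-\beta)$. If $\infty\in\Sigma_f$, choose a third root~$\gamma$. Otherwise $n=\nu\geq4$, and we choose two further roots $\gamma,\delta$. In the respective cases,
\[
\xi=\frac{\alpha-\beta}{\alpha-\gamma}\qquad\text{or}\qquad
\xi=\frac{(\alpha-\beta)(\delta-\gamma)}{(\alpha-\gamma)(\delta-\beta)}
\]
is a cross-ratio of~$\Sigma_f$. The roots are integral, and the denominators are units because the reduction has no triple root. Therefore $e/2\leq v_\Fq(\xi)\leq\kappa_\Fq$, as claimed.

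By~\eqref{E:sum}, we obtain $0\leq v_\Fq(\Delta(f))\leq n\kappa_\Fq$ for all $\Fq\notin S$ and all $f\in\calF$. Hence there are finitely many possibilities for the ideal $\Delta(f)\calO_S$, and the result follows from Theorem~\ref{T:Gyory}.
\end{proof}

Taking $T=S$ gives part~(1) of Theorem~\ref{T:main} and Theorem~\ref{T:forms}.

\begin{proof}[Proof of Theorem~\ref{T:equation}]
Take $K=\Q$ and $S=\emptyset$, and let $T$ be the set of primes dividing~$c$. If $(f,z)$ is a non-trivial primitive solution, then $f$ is nodal and has at most one thickness at each prime~$q$. By~\eqref{E:sum}, this thickness equals $v_q(c)+kv_q(z)$, which is a multiple of $k$ for $q\notin T$. By Theorem~\ref{T:general}, there are finitely many $f$ up to equivalence. As $\Z^\times=\{\pm1\}$, each equivalence class is a union of at most two translation classes. Finally, $\Delta(f)$ determines $z$ up to sign.
\end{proof}

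The next argument is the one used by Granville~\cite{Gra} and Heath-Brown~\cite{HB} for Fermat's equation.

\begin{proof}[Proof of Corollary~\ref{C:density}]
Let $E$ be the set of exponents $k$ for which the conclusion fails. Let $\ell\geq7$ be a prime, so that $(n,\ell)$ is hyperbolic. Equivalent polynomials have the same thicknesses, so by part~(1) of Theorem~\ref{T:main} the thicknesses of the $\ell$-nodal polynomials of degree $n$ are bounded. If $k\in E$ is a multiple of $\ell$, then one of these polynomials has a thickness $\geq k$. Thus $E$ contains only finitely many multiples of~$\ell$. The upper density of $E$ is therefore at most $\prod_{7\leq\ell\leq X}(1-1/\ell)$ for every~$X$, and this product tends to~$0$.
\end{proof}

\section{The non-hyperbolic signatures}\label{S:sharp}

In this section, we prove part~(2) of Theorem~\ref{T:main}. Let
\[
D_n(x,a)=x^n-nax^{n-2}+\cdots\in\Z[x,a]
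\]
be the Dickson polynomial, characterized by
\begin{equation}\label{E:Dickson}
D_n(w+a/w,a)=w^n+(a/w)^n ,
\end{equation}
and set $f_{a,b}(x)=D_n(x,a)-2b$. When $n$ is an odd prime, the curves $y^2=f_{a,b}(x)$ are twists of those in~\cite{TTV}. They include Kraus' Frey hyperelliptic curves, whose discriminant and nodal reduction are determined in~\cite[Sections~3 and~5]{BCDF}. We need a version of these computations for all $n$, which also gives the thicknesses.

\begin{lemma}\label{L:Dickson}
Assume that $S$ contains the primes dividing~$2n$. Let $a,b\in\calO_S$ be non-zero and coprime, with $a^n\neq b^2$. Then $f_{a,b}$ is nodal, and each of its thicknesses at $\Fq\notin S$ equals $v_\Fq(a^n-b^2)$.
\end{lemma}
\begin{proof}
Write $f=f_{a,b}$. Let $c$ be a square root of $a$ and $\xi$ a primitive $2n$-th root of unity. Differentiating~\eqref{E:Dickson}, we find that the roots of $f'$ are
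\[
x_i=c(\xi^i+\xi^{-i}),\quad1\leq i\leq n-1,\qquad\text{and that}\qquad f(x_i)=2\bigl((-1)^ic^n-b\bigr).
\]
These values are non-zero, so $\Delta(f)\neq0$.

Let $\Fq\notin S$. If $\Fq\mid a$, then $f$ reduces to the separable polynomial $x^n-2b$ and there is nothing to prove. Otherwise the $x_i$ have distinct reductions. The reduction of $f'$ is then separable, so that of $f$ has no triple root.

Any double root is the reduction of some~$x_i$. Let $\alpha,\beta$ be the roots of $f$ above it. As $f'(x_i)=0$ and $f''(x_i)/2$ is a unit, Taylor expansion at $x_i$ gives
\[
v_\Fq(f(x_i))=2v_\Fq(\alpha-x_i),\qquad v_\Fq(f'(\alpha))=v_\Fq(\alpha-x_i).
\]
We also have $v_\Fq(f'(\alpha))=v_\Fq(\alpha-\beta)$, so the thickness is $v_\Fq(f(x_i))$. Finally, $c^n-b$ and $-c^n-b$ differ by a unit and have product $b^2-a^n$. The one that is not a unit therefore has valuation $v_\Fq(a^n-b^2)$.
\end{proof}

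\begin{proof}[Proof of part~(2) of Theorem~\ref{T:main}]
We first produce many coprime solutions of $a^n-b^2=z^k$, by the standard construction (see~\cite{DG}). Since $1/2+1/n+1/k\geq1$, there is a Galois covering $\varphi:X\to\PP^1$ over $\overline\Q$, with $X$ of genus at most~$1$, whose ramification indices above $0,1,\infty$ are $n,2,k$. Indeed, if the inequality is strict, we take the quotient of $\PP^1$ by a dihedral group, $A_4$, $S_4$ or~$A_5$. Otherwise $(n,k)$ is $(3,6)$, $(4,4)$ or $(6,3)$, and we take the quotient of an elliptic curve by an automorphism of order $4$ or~$6$.

Choose a number field $K_0$ over which $\varphi$ is defined and $X(K_0)$ is infinite. The divisors $\varphi^*(0)$, $\varphi^*(1)$ and $\varphi^*(\infty)$ are divisible by $n$, $2$ and $k$, respectively. This remains true on a smooth projective model of $\varphi$ over $\calO_{K_0,S_0}$, for a suitable finite set~$S_0$. We enlarge $S_0$ so that $2n$ is invertible in this ring and the ring is principal.

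Let $t\in\varphi(X(K_0))\setminus\{0,1,\infty\}$. Pulling back these divisors along a point above $t$, we get
\[
t=\frac{\varepsilon a_0^n}{z^k},\qquad t-1=\frac{\varepsilon'b_0^2}{z^k},
\]
where $\varepsilon,\varepsilon'$ are units and $a_0,b_0,z\in\calO_{K_0,S_0}$ are non-zero, with $a_0b_0$ coprime to~$z$. As $\varepsilon a_0^n-\varepsilon'b_0^2=z^k$, the elements $a_0$ and $b_0$ are coprime.

Let $K$ be obtained from $K_0$ by adjoining the $2n$-th roots of all $S_0$-units. It is a number field, since the group of $S_0$-units is finitely generated. Let $S$ be the set of primes of $K$ above~$S_0$. For each $t$ as above, we obtain coprime non-zero $a,b\in\calO_S$ with
\[
a^n-b^2=z^k,\qquad\frac{a^n}{b^2}=\frac t{t-1}.
\]
By Lemma~\ref{L:Dickson}, the polynomial $f_{a,b}$ is $k$-nodal.

Suppose that $f_{a',b'}(x)=u^{-n}f_{a,b}(ux+r)$. Comparing the coefficients of $x^{n-1}$ gives $r=0$. Comparing those of $x^{n-2}$, and then the constant terms, gives $(a',b')=(a/u^2,b/u^n)$. Hence $a^n/b^2$ depends only on the equivalence class of~$f_{a,b}$. Since $t$ takes infinitely many values, there are infinitely many classes.
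\end{proof}

\begin{remark}
Lemma~\ref{L:Dickson} also gives examples in hyperbolic signature. The identity $2^7+17^3=71^2$ shows that
\[
f_{2,71}=x^7-14x^5+56x^3-56x-142
\]
is $3$-nodal over $\Z[1/14]$. Modulo $17$, it has three double roots, each of thickness~$3$.
\end{remark}

\begin{remark}
The threshold in Theorem~\ref{T:main} has a group-theoretic counterpart. By a theorem of Coxeter~\cite{Cox}, the quotient of the braid group on $n$ strands by the $k$-th powers of the half-twists is finite exactly when $1/n+1/k>1/2$.
\end{remark}

\section{Hyperelliptic curves with given torsion representation}\label{S:torsion}

In this last section, we prove Theorem~\ref{T:torsion} and Corollary~\ref{C:isogeny}. Let $g\geq2$, and let $H$ be the curve $y^2=f(x)$ or $y^2=F(x,1)$, where $f$ is a nodal polynomial of degree $2g+1$ and $F$ is a nodal form of degree $2g+2$. Write $J=\Jac(H)$.

\begin{lemma}\label{L:unramified}
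Let $\Fq\notin S$ be a prime not dividing~$2N$. If $J[N]$ is unramified at $\Fq$, then all the thicknesses at $\Fq$ are multiples of~$N$.
\end{lemma}
\begin{proof}
We work over $R_\Fq$, replacing $F$ by a local model. The equation of $H$ defines a double covering of $\PP^1_{R_\Fq}$. It is smooth except at one point above each double root of the reduction. In the notation of~\eqref{E:Hensel}, write $f_i=(x-a_i)^2-d_i$. The other factors are units at the corresponding point, so the covering is given there, \'etale locally, by $y^2=(x-a_i)^2-d_i$. This equation has the form $XY=d_i$ with $v_\Fq(d_i)=e_i$. The model is thus semistable, with nodes of thickness $e_1,\dots,e_s$.

Let $\Gamma$ be the dual graph of the special fibre, with oriented edges $\epsilon_1,\dots,\epsilon_s$. We use Grothendieck's description of the inertia action~\cite[Expos\'e~IX, \S\S9--12]{SGA7}. The monodromy pairing on $H_1(\Gamma,\Z)$ is the restriction of the pairing for which the $\epsilon_i$ are orthogonal and $\langle\epsilon_i,\epsilon_i\rangle=e_i$. Moreover, inertia acts trivially on $J[N]$ if and only if the monodromy pairing takes values in~$N\Z$.

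If the reduction of the polynomial is not a square, the special fibre is irreducible. Each $\epsilon_i$ is then a cycle, and $N$ divides $\langle\epsilon_i,\epsilon_i\rangle=e_i$. Otherwise $\Gamma$ has two vertices joined by $s=g+1\geq3$ edges, which we orient in the same direction. Given $i$, choose two other distinct indices $i',i''$. Then $N$ divides $\langle\epsilon_i-\epsilon_{i'},\epsilon_i-\epsilon_{i''}\rangle=e_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torsion}]
Let $T$ consist of $S$, the primes dividing $2N$, and the primes at which $V$ is ramified. If $J[N]\simeq V$, then by Lemma~\ref{L:unramified} all thicknesses at primes outside $T$ are multiples of~$N$. In the first part, the hypothesis says that $(2g+1,N)$ is hyperbolic. In the second, it says that $(2g+2,N)$ is hyperbolic and that $m\mid2g+2$.

In both cases, Theorem~\ref{T:general} with $k=N$ leaves finitely many equivalence classes. Equivalent polynomials or forms define curves that differ by a quadratic twist by an $S$-unit. As $\calO_S^\times/\calO_S^{\times2}$ is finite, the theorem follows.
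\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:isogeny}]
By Theorem~\ref{T:torsion} with $N=\ell^2$, only finitely many of the curves satisfy $J[\ell^2]\simeq A[\ell^2]$. Suppose that one of them satisfies $J[\ell^e]\simeq A[\ell^e]$ for all~$e$. The sets of such isomorphisms form an inverse system of non-empty finite sets, so the $\ell$-adic Tate modules of $J$ and $A$ are isomorphic. By Faltings' isogeny theorem~\cite{Fal}, the varieties $J$ and $A$ are then $K$-isogenous. Each of the remaining curves satisfies $J[\ell^e]\not\simeq A[\ell^e]$ for all large~$e$, and it suffices to choose $e\geq2$ large enough for all of them.
\end{proof}

\end{document}
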